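\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Sp{{\mathbb S}}
\newcommand\one{{\mathbf 1}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\UU{{\mathcal U}}
\def\ZZ{{\mathcal Z}}
\def\eps{{\varepsilon}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\title[Entropic chaos for the hard-sphere gas]
{Entropic chaos for the hard-sphere gas\\ with a vanishing noise}
\author{Claude}
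\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ hard spheres of diameter $\eps$ on the torus in the Boltzmann--Grad scaling. Collisions are deterministic. The direction of each velocity is perturbed by an energy preserving noise of size $\sigma\to0$, which leaves no trace in the limit equation.

We prove that entropic chaos is propagated as soon as $\sigma/\eps\to\infty$, for as long as the solution of the spatially inhomogeneous Boltzmann equation is continuous and bounded by a Maxwellian. The Gibbs entropy per particle then converges to Boltzmann's $H$ functional. The threshold is sharp: the conclusion fails when $\sigma=O(\eps)$.

If the solution relaxes to equilibrium, the limit is uniform over all $t\ge0$, and for conditioned product data deviations of the empirical measure are exponentially unlikely, again uniformly in time. The proof shows that entropic chaos is both a sufficient hypothesis and a conclusion of Lanford's short time theorem, which can therefore be iterated.
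\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
One aim of Kac's program \cite{Kac} was to justify the $H$-theorem, by showing that the entropy per particle of an $N$-particle law converges to the entropy of the solution of the Boltzmann equation. This property was named entropic chaos in \cite{CCLLV}. Its propagation was proved by Mischler and Mouhot \cite{MM}, together with propagation of chaos uniformly in time. Carrapatoso \cite{Carr} developed the theory on the Boltzmann sphere and obtained rates for Maxwellian molecules.

These results concern a jump process without positions, in which collision partners and angles are drawn at random. In a gas of hard spheres both are decided by the geometry. There the program fails as stated: by Liouville's theorem the Gibbs entropy is constant, whereas Boltzmann's functional decreases. It has long been argued that tiny perturbations from the outside should remove this contradiction, see for instance \cite{Blatt}. We determine how large a perturbation is needed to carry out Kac's program for hard spheres.

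Let $d\ge2$, $\T^d=\R^d/\Z^d$ and $E=\T^d\times\R^d$. We write $z_i=(x_i,v_i)$, $Z=(z_1,\dots,z_k)$, $|V|^2=\sum_i|v_i|^2$, and
\[
\DD_k=\{Z\in E^k:\ |x_i-x_j|>\eps\ \text{ for } i\ne j\},\qquad N\eps^{d-1}=1 .
\]
The $N$ spheres move in straight lines. When two of them touch, with unit normal $\omega$, their velocities $v,v_*$ become
\[
v'=v-((v-v_*)\cdot\omega)\,\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\,\omega .
\]
Outside a null set this flow is defined for all times, with locally finitely many collisions, all binary and non-grazing. It preserves the Lebesgue measure on $\DD_N$ \cite{Alexander,GST}.

We perturb it as follows. At the $n$-th positive time of a grid of step $h$ (its offset is arbitrary), each velocity receives a \emph{kick}
\begin{equation}\label{eq:kick}
v_i\longmapsto \exp\big(\sigma\sqrt h\,\mathsf A_{i,n}\big)\,v_i .
\end{equation}
The $\mathsf A_{i,n}$ are independent antisymmetric matrices with independent standard Gaussian entries above the diagonal. We call $\theta_i=(\mathsf A_{i,n})_n$ the \emph{noise} of particle $i$ and denote its law by $P$. The parameters $h>0$ and $\sigma\ge0$ depend on $N$, and throughout the paper
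\[
h\to0\quad\text{and}\quad\sigma\to0\qquad\text{as }N\to\infty .
\]
The speed at which $h$ vanishes plays no role. Thus the direction of each velocity performs a discretized Brownian motion, and turns by an angle of order $\sigma$ in one mean free time. For each value of the noise, the dynamics is an invertible map which preserves the energy and the Lebesgue measure.

We denote by $F^N_t$ the law of the configuration $Z(t)$ when $Z(0)$ has a symmetric law $F^N_0$ on $\DD_N$ and is independent of the noise. The limit equation is
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f)=\int_{\R^d\times\Sp^{d-1}}((v-v_*)\cdot\omega)_+\,(f'f_*'-ff_*)\,dv_*\,d\omega ,
\end{equation}
where $f'=f(t,x,v')$, $f_*=f(t,x,v_*)$ and $f_*'=f(t,x,v_*')$.

\subsection{Definitions and main results}
We identify measures with their densities and write $\Pi_kF$ for the $k$-th marginal of $F$. The relative entropy is $H(F|G)=\int\log(dF/dG)\,dF$. The Gaussian $\gamma(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$ is seen as a probability measure on $E$.

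\begin{definition}[Entropic chaos]
A sequence of symmetric probability measures $F^N$ on $E^N$ is $f$-chaotic if $\Pi_kF^N\wto f^{\otimes k}$ weakly for every $k$. It is entropically $f$-chaotic if in addition
\[
\frac1N\,H(F^N|\gamma^{\otimes N})\to H(f|\gamma)<\infty .
\]
\end{definition}

We shall also use the transport distance associated with the Hamming metric,
\[
W_H(F,G)=\inf\Big\{\frac1N\,\E\,\#\{i:z_i\ne y_i\}\ :\ \law(Z)=F,\ \law(Y)=G\Big\},
\]
and the quantity
\[
\Delta(F,f)=W_H(F,f^{\otimes N})+\Big|\frac1N\,H(F|\gamma^{\otimes N})-H(f|\gamma)\Big| .
\]
For symmetric $F$ we have $\|\Pi_kF-f^{\otimes k}\|_{L^1}\le2k\,W_H(F,f^{\otimes N})$. Hence $\Delta(F^N,f)\to0$ implies entropic chaos, with convergence of the marginals in $L^1$.

\begin{definition}[Regular solution]\label{def:reg}
A regular solution on $[0,T]$ is a continuous function $f\ge0$ on $[0,T]\times E$ of mass one, which solves \eqref{eq:B} integrated along characteristics, and such that for some $A\ge1$ and $\beta>0$
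\[
f\le AM,\qquad M(v)=(\beta/\pi)^{d/2}e^{-\beta|v|^2}.
\]
\end{definition}

No smallness is required of $A$ or $T$. Our main result is the following.

\begin{thm}\label{thm:main}
Assume $\sigma/\eps\to\infty$. Let $f$ be a regular solution on $[0,T]$, and let $F^N_0$ be any entropically $f_0$-chaotic sequence carried by $\DD_N$.
\begin{enumerate}[(i)]
\item $F^N_t$ is entropically $f_t$-chaotic for every $t\le T$. More precisely,
\[
\lim_{N\to\infty}\ \sup_{t\in[0,T]}\Delta(F^N_t,f_t)=0 .
\]
\item If moreover $f_0\ge e^{-\alpha(1+|v|^2)}$ for some $\alpha>0$, then for all $t\le T$ and $k\ge1$
\[
\frac1N\,H(F^N_t|f_t^{\otimes N})\to0,\qquad H(\Pi_kF^N_t|f_t^{\otimes k})\to0 .
\]
\end{enumerate}
\end{thm}

The Gibbs entropy changes only at the kicks. Nevertheless, in the limit its variation is the one given by the $H$-theorem, and does not depend on $\sigma$ or $h$. Note also that entropic chaos is preserved by reversing all velocities. If this is done at time $t$, the gas does not retrace its past: it follows \eqref{eq:B} from the datum $f_t(x,-v)$, for as long as that solution is regular.

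Convergence of the entropy allows us to remove the restriction to finite times.

\begin{thm}\label{thm:unif}
Assume $\sigma/\eps\to\infty$. Let $f$ be a regular solution on every bounded interval, with $H(f_t|\gamma)\to0$ as $t\to\infty$. If $F^N_0$ is entropically $f_0$-chaotic and carried by $\DD_N$, then
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \Delta(F^N_t,f_t)=0 .
\]
\end{thm}

In particular the entropy per particle relaxes on a time scale independent of $N$, and the limits $N\to\infty$ and $t\to\infty$ commute. For $d=3$ the hypothesis on $f$ holds for all small smooth perturbations of $\gamma$ with the same mass, momentum and energy, in the weighted norms of \cite{Ukai}.

The basic example of initial datum is the \emph{conditioned tensor product}
\[
[f_0^{\otimes N}]_{\DD_N}=\ZZ_N^{-1}f_0^{\otimes N}\one_{\DD_N},\qquad \ZZ_N=\int_{\DD_N}f_0^{\otimes N}.
\]

\begin{thm}\label{thm:conc}
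Let $J=[0,T]$ in the setting of Theorem~\ref{thm:main}, or $J=[0,\infty)$ in that of Theorem~\ref{thm:unif}, and let $F^N_0=[f_0^{\otimes N}]_{\DD_N}$. For every bounded measurable $g$ and every $\kappa>0$ there is $c>0$ such that, for $N$ large,
\[
\sup_{t\in J}\ \PP\Big(\Big|\frac1N\sum_{i=1}^Ng(z_i(t))-\int_Eg\,f_t\Big|>\kappa\Big)\le e^{-cN}.
\]
\end{thm}

The condition $\sigma\gg\eps$ says that during one free flight the noise moves a sphere by many diameters. It cannot be weakened.

\begin{thm}\label{thm:sharp}
Assume $\sigma=O(\eps)$, and let $f$ and $F_0^N$ be as in Theorem~\ref{thm:main}. There is $\tau>0$, depending only on $d,A,\beta,T$, such that for every $t\in(0,\tau]$ at which $f'f'_*\not\equiv ff_*$,
\[
\liminf_{N\to\infty}W_H(F^N_t,f_t^{\otimes N})>0,\qquad
\liminf_{N\to\infty}\frac1N\,H(F^N_t|\gamma^{\otimes N})>H(f_t|\gamma).
\]
\end{thm}

All statements of the paper also hold along subsequences. We do not obtain a rate of convergence for $\Delta$.

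\subsection{Strategy}
Lanford's theorem holds up to a time $\tau$ which depends only on $d$, $A$ and $\beta$. It cannot be iterated as it stands, because its conclusion is weaker than its hypothesis. We close this gap from both sides.

On the side of the hypothesis, an entropically chaotic configuration can be coupled to a conditioned product one so that only $o(N)$ particles differ. We prove that up to time $\tau$ these particles influence only $o(N)$ others. This follows from an exponential moment for the collision clusters of two copies of the gas, and needs no noise.

On the side of the conclusion, the decrease of the Gibbs entropy equals the mutual information between the final configuration and the noise. To bound it from below, we follow the particles backward for a short time and record which pairs touch. With the true noise, the contacts have density $f'f'_*$. If the noise of one particle is resampled and $\sigma\gg\eps$, they have density $ff_*$. The relative entropy between these two families of contacts is Boltzmann's entropy production. The $o(N)$ particles that we do not control are left out of the comparison, at the cost of the information needed to name them.

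\subsection{Previous works}
For spatially homogeneous jump processes, entropic chaos is studied in \cite{CCLLV,HM,MM,Carr}; see \cite{BBO} for a recent variational approach. The properties in Theorem~\ref{thm:main}(ii) are the analogues of the strong notions of chaos discussed in \cite{CCLLV,Carr}. The idea of proving entropic chaos through a lower bound on the microscopic entropy production comes from \cite{MM}.

Without noise, \eqref{eq:B} was derived for short times by Lanford \cite{Lanford}, see \cite{GST}, and large deviations for short times were obtained in \cite{BGSSann}. Deng, Hani and Ma \cite{DHM1,DHM2} reached the whole lifespan of a Gaussian bounded solution. On $\T^2$ and $\T^3$ they prove $L^1$ convergence of the correlation functions with a rate, for grand canonical conditioned product data and times $t\ll(\log|\log\eps|)^{1/2}$. We neither use nor recover their theorem, since we need $\sigma\gg\eps$. In exchange we obtain the convergence of the entropy, which is false for $\sigma=0$, we allow all entropically chaotic data, and we cover the whole half line $t\ge0$.

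A noise which disappears in the limit was used by Olla, Varadhan and Yau \cite{OVY} to derive the Euler equations. Their method, a Gronwall estimate on the relative entropy, differs from ours. Rezakhanlou \cite{Reza} derived \eqref{eq:B} from a model in which nearby particles collide only with a small probability, and $N\eps^{d-1}\to\infty$.

Two of our tools are borrowed. Lemma~\ref{lem:lanford} is Lanford's argument, with kicks added. The translation argument of Lemma~\ref{lem:merge} is the one used for a single copy of the gas in the cluster expansion of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}.

\subsection{Organization of the paper}
Section~\ref{sec:chaos} gathers properties of entropically chaotic sequences. Section~\ref{sec:short} describes the evolution of the conditioned tensor product for short times. Sections~\ref{sec:stab} and~\ref{sec:prod} contain the two main estimates, on stability and on entropy production. The theorems above are proved in Section~\ref{sec:appli}. Two elementary lemmas are left to the appendix.

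From now on $f$ is a regular solution on $[0,T]$, and $C$ denotes constants depending only on $d,A,\beta$. We put $\tau=\min(\tau_0,T)$, where $\tau_0=\tau_0(d,A,\beta)\le1$ is small enough for Lemma~\ref{lem:lanford} and Theorem~\ref{thm:stab}. The number $N$ is always large, and $o(1)$ refers to $N\to\infty$.

\section{Entropically chaotic sequences}\label{sec:chaos}

We use freely the chain rule, convexity, lower semicontinuity and superadditivity of the relative entropy, as well as the inequality
\begin{equation}\label{eq:DV}
\int\phi\,dF\le H(F|G)+\log\int e^{\phi}\,dG .
\end{equation}
We also need Marton's inequality \cite{Marton}: for a probability measure $m$ on a Polish space,
\begin{equation}\label{eq:marton}
W_H(F,m^{\otimes N})^2\le\frac1{2N}\,H(F|m^{\otimes N}).
\end{equation}

\subsection{Relations between notions of chaos}
For a density $g$ and $a\in(0,1/2)$ we set $g^a=(1-a)g+aM$. A \emph{centered Maxwellian} is a probability density proportional to $e^{-b|v|^2}$, $b>0$.

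\begin{lemma}\label{lem:chaos}
Let $g\le AM$ be a continuous probability density, and let $F^N$ be symmetric with $\Pi_1F^N\wto g$. For every centered Maxwellian $M_1$,
\begin{equation}\label{eq:lsc}
\liminf_N\frac1N\,H(F^N|M_1^{\otimes N})\ge H(g|M_1).
\end{equation}
Suppose that $\frac1NH(F^N|M_1^{\otimes N})\to H(g|M_1)$ for one such $M_1$. Then this holds for all of them, $\int|v|^2\,\Pi_1F^N\to\int|v|^2g$, and
\begin{equation}\label{eq:ga}
\lim_N\frac1N\,H\big(F^N|(g^a)^{\otimes N}\big)\le2a,\qquad \Delta(F^N,g)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:lsc} follows from superadditivity and lower semicontinuity. Let $M_2$ have a larger variance than $M_1$. Then $\log(M_2/M_1)=c|v|^2+c'$ with $c>0$. Subtracting \eqref{eq:lsc} for $M_2$ from the assumed limit gives $\limsup\int|v|^2\Pi_1F^N\le\int|v|^2g$. So the energies converge, and the entropies converge for every centered Maxwellian.

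The function $\log(g^a/M)$ is bounded and continuous. Therefore
\[
\frac1NH\big(F^N|(g^a)^{\otimes N}\big)=\frac1NH(F^N|M^{\otimes N})-\int\Pi_1F^N\log\frac{g^a}M\ \to\ H(g|g^a)\le-\log(1-a)\le2a .
\]
By \eqref{eq:marton}, $\limsup W_H(F^N,g^{\otimes N})\le\sqrt a+a$, and $a$ is arbitrary.
\end{proof}

\subsection{Conditioned tensor product}
\begin{lemma}\label{lem:tensor}
Let $G^N_0=[f_0^{\otimes N}]_{\DD_N}$. Then $\log\ZZ_N=o(N)$ and $\Pi_kG^N_0\le2^kf_0^{\otimes k}$ for all $k\le N$. For fixed $k$, uniformly on $E^k$,
\[
\Pi_kG^N_0=(1+O(\eps))\,f_0^{\otimes k}\one_{\DD_k}.
\]
Moreover $G^N_0$ is entropically $f_0$-chaotic.
\end{lemma}

\begin{proof}
Let $\ZZ_m=\int_{\DD_m}f_0^{\otimes m}$. The spatial density of $f_0$ is at most $A$ and $N\eps^d=\eps$, so $(1-C\eps)\ZZ_m\le\ZZ_{m+1}\le\ZZ_m$ for $m<N$. We have $\Pi_kG_0^N=f_0^{\otimes k}\one_{\DD_k}\,q/\ZZ_N$, where $q\le\ZZ_{N-k}$ and, by a union bound, $q\ge\ZZ_{N-k}-Ck\eps\,\ZZ_{N-k-1}$. This gives the first three claims. Finally,
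\[
\frac1NH(G^N_0|M^{\otimes N})=\int\Pi_1G^N_0\,\log\frac{f_0}M-\frac1N\log\ZZ_N\to H(f_0|M),
\]
and Lemma~\ref{lem:chaos} applies.
\end{proof}

\subsection{Chaotic inputs}
For Theorem~\ref{thm:conc} we need to let the noise depend slightly on the initial configuration.

\begin{definition}
An $f_0$-chaotic input is a sequence of symmetric laws $\QQ^N$ for the pairs $(z_i(0),\theta_i)_{i\le N}$ such that the law $F^N_0$ of $Z(0)$ is carried by $\DD_N$ and entropically $f_0$-chaotic, and
\[
e_N:=H(\QQ^N|F^N_0\otimes P^{\otimes N})=o(N).
\]
We still write $F^N_t$ for the law of $Z(t)$.
\end{definition}

The setting of the introduction is the case $e_N=0$.

\begin{lemma}\label{lem:liouville}
For a chaotic input, $0\le s\le t$ and any centered Maxwellian $M_1$,
\begin{gather}
H(F^N_t|M_1^{\otimes N})+H\big(\law(Z(t),\theta)\,\big|\,F^N_t\otimes P^{\otimes N}\big)=H(F^N_0|M_1^{\otimes N})+e_N,\label{eq:liouville}\\
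H\big(\law(Z(s),\theta_{>s})\,\big|\,F^N_s\otimes P^{\otimes N}\big)\le e_N,\label{eq:restart}\\
H(F^N_t|M_1^{\otimes N})\le H(F^N_s|M_1^{\otimes N})+e_N,\label{eq:mono}
\end{gather}
where $\theta_{>s}$ stands for the kicks after time $s$.
\end{lemma}

\begin{proof}
The map $(Z(0),\theta)\mapsto(Z(t),\theta)$ is invertible and preserves $\one_{\DD_N}M_1^{\otimes N}\otimes P^{\otimes N}$. So it preserves the entropy relative to $M_1^{\otimes N}\otimes P^{\otimes N}$, and the chain rule gives \eqref{eq:liouville}. The left side of \eqref{eq:restart} is the mean relative entropy of $\theta_{>s}$ given $Z(s)$. By convexity it is at most the same quantity given $(Z(0),\theta_{\le s})$, which is at most $e_N$ by the chain rule. Applying \eqref{eq:liouville} from time $s$ gives \eqref{eq:mono}.
\end{proof}

\section{Short time evolution of the conditioned tensor product}\label{sec:short}

In this section $Y(t)=(y_1(t),\dots,y_N(t))$ is the system with input $G^N_0\otimes P^{\otimes N}$. Its law is $G^N_t$, and $G_k(t)=\Pi_kG^N_t$.

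We shall use the following remark several times.
\begin{enumerate}
\item[(S)] Suppose that two spheres are in contact, with relative position $\eps\omega$. If, in the direction of time considered, their relative velocity keeps a positive component along $\omega$, then their relative position, lifted to $\R^d$, stays in $\{y\cdot\omega>\eps\}$.
\end{enumerate}
By Lemma~\ref{lem:noise}(i), the rotations accumulated on subintervals of $[0,\tau]$ tend to the identity, uniformly and in probability. So with probability tending to one, two spheres which separate transversally do not touch again, unless one of them collides or they wind around the torus.

\subsection{Lanford's argument}
Fix $0\le s\le t$. Let $G_k(t,Z|\theta)$ be the density of $(y_1(t),\dots,y_k(t))$ given the kicks of these $k$ particles in $(s,t]$.

Take times $t>t_1>\dots>t_n>s$, labels $j_l\le k+l-1$, and vectors $\omega_l\in\Sp^{d-1}$, $v_{k+l}\in\R^d$. The associated \emph{pseudo-trajectory} starts from $Z\in\DD_k$ at time $t$ and follows the backward hard-sphere dynamics, undoing the kicks. At time $t_l$ a sphere $k+l$ is adjoined at $x_{j_l}+\eps\omega_l$, with velocity $v_{k+l}$ and an independent noise. Let $b_l=(v_{k+l}-v_{j_l}(t_l^+))\cdot\omega_l$. If $b_l>0$, the new pair is scattered at once. With $Z_{k+n}(s)$ the configuration reached at time $s$, we have for almost every $Z$
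\begin{equation}\label{eq:duhamel}
G_k(t,Z|\theta)=\sum_{n=0}^{N-k}\frac{(N-k)!}{(N-k-n)!\,N^n}\sum_{j_1,\dots,j_n}\int\E\Big[G_{k+n}\big(s,Z_{k+n}(s)\big)\prod_{l=1}^nb_l\Big]\prod_{l=1}^n dt_l\,d\omega_l\,dv_{k+l}.
\end{equation}
The expectation is over the noises of the adjoined spheres. The integrand is zero if a sphere is adjoined with an overlap, or if the pseudo-trajectory is not defined.

On an interval without kicks, \eqref{eq:duhamel} is the classical iterated form of the BBGKY hierarchy. It holds for measurable densities with a Gaussian bound, and its right side does not depend on their versions, up to a null set of $Z$ \cite{Simonella,GST}. Symmetry is needed only in the labels which are integrated out, as in \cite{BGS}. This symmetry survives our conditioning. At a kick, each marginal of order at least $k$ is composed with the inverse rotations and averaged over those of the labels larger than $k$. Substituting these formulas into each other over the finitely many kicks gives \eqref{eq:duhamel}.

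We define $G_k(t,\cdot)$ everywhere as the right side of \eqref{eq:duhamel} for $s=0$, averaged over $\theta$. Consider the open set
\[
\Omega_k(t)=\{Z\in E^k:\ x_i-rv_i\ne x_j-rv_j\ \text{ for all } i\ne j,\ r\in[0,t]\}.
\]

\begin{lemma}\label{lem:lanford}
If $\tau_0$ is small enough, the following holds for $t\le\tau$.
\begin{enumerate}[(i)]
\item $G_k(t,Z|\theta)$ and $|G_k(t,Z)|$ are at most $C^ke^{-\beta|V|^2/2}$.
\item Let $s=t-\eta\ge0$ with $\eta\le1/C$. Let $Z^-$ be the state at time $s$ of two isolated spheres with noise $\theta$ which are in the state $Z$ at time $t$. Then almost everywhere on $\DD_2$
\[
|G_2(t,Z|\theta)-G_2(t-\eta,Z^-)|\le C\eta\,e^{-\beta|V|^2/4}.
\]
\item $G_k(t)\to f_t^{\otimes k}$ locally uniformly on $\Omega_k(t)$, and $\sup_{t\le\tau}\|G_1(t)-f_t\|_{L^1}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: bounds.} Suppose $|G_m(s)|\le K^me^{-b|V|^2}$ for all $m$. Let $\EE=|V|^2+\sum_l|v_{k+l}|^2$. Collisions and kicks preserve the energy, so
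\[
\sum_{j_l}|b_l|\le(k+n)\,(1+|v_{k+l}|)\,\big(1+\sqrt{\EE/n}\big).
\]
Moreover $(1+\sqrt{\EE/n})^ne^{-b\EE/2}\le C_b^n$ and $(k+n)^n/n!\le e^{k+n}$. Hence the term of order $n$ in \eqref{eq:duhamel}, with absolute values inside, is at most
\begin{equation}\label{eq:term}
(eK)^k\,\big(C_bK(t-s)\big)^n\,e^{-b|V|^2/2}.
\end{equation}
Taking $s=0$ and $b=\beta$, Lemma~\ref{lem:tensor} gives (i) when we condition on the kicks in $(0,t]$. The other cases follow by averaging. Taking next $s=t-\eta$ and $b=\beta/2$, and summing over $n\ge1$, gives (ii).

\smallskip\noindent
\emph{Step 2: convergence.} Iterating \eqref{eq:B} shows that $f_t^{\otimes k}$ is the sum of the series \eqref{eq:duhamel} with $s=0$, $\eps=\sigma=0$, prefactors equal to one and data $f_0^{\otimes(k+n)}$. Indeed the remainder tends to zero by \eqref{eq:term}. In this series the points move freely between adjunctions.

Let $Z\in\Omega_k(t)$. We claim that for almost all parameters $b_l\neq0$ for all $l$, and no two points of this limiting pseudo-trajectory coincide, except a new pair at its adjunction. We argue by induction on $l$. At time $t_l$, a velocity which is unchanged creates no new coincidence. Each new or modified velocity, and the relative velocity of the new pair, has an absolutely continuous distribution under $d\omega_l\,dv_{k+l}$. A coincidence forces one of them into a countable union of lines, which is null since $d\ge2$. This proves the claim.

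Let now $Z^N\to Z$ and $t^N\to t$, and fix such parameters. By Lemma~\ref{lem:noise}(i) and (S), with probability tending to one the pseudo-trajectory from $(t^N,Z^N)$ has no overlap and no collision other than the adjunctions. It then converges in probability to the limiting one. By Lemma~\ref{lem:tensor}, the continuity of $f_0$ and the domination of Step 1, $G_k(t^N,Z^N)\to f_t^{\otimes k}(Z)$. This proves the locally uniform convergence. Since $\Omega_1(t)=E$, it also proves the last claim, by (i).
\end{proof}

\subsection{Backward contacts}\label{ssec:links}
Fix a \emph{window} $(t-\eta,t]\subset(0,\tau]$, with $\eta$ as in Lemma~\ref{lem:lanford}(ii) and independent of $N$. In this subsection noises are restricted to the window. A state $z$ at time $t$ and a noise $\vartheta$ determine a \emph{free path} on the window, with kicks but without collisions.

We say that $(z_1,\vartheta_1)$ and $(z_2,\vartheta_2)$ are \emph{linked}, and write $(z_1,\vartheta_1)\sim(z_2,\vartheta_2)$, if $(z_1,z_2)\in\DD_2$ and the two free paths are at distance $\eps$ at some time of the window. Let $r$ be the latest such time, and let $(x,v)$ and $(x-\eps\omega,v_*)$ be the two states at time $r$. The \emph{parameter} of the link is $p=(r,x,v,v_*,\omega)$. We put
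\[
d\nu=((v-v_*)\cdot\omega)_+\,dx\,dv\,dv_*\,d\omega,\qquad d\mu=dr\,d\nu .
\]
In integrals over $p$, the solution $f$ is evaluated at $(r,x)$.

Conversely, given $p$ and the two noises, follow the two free paths forward from time $r$. Let $\Xi(p)$ be their state at time $t$. Let $\chi(p)=1$ if they stay at distance larger than $\eps$ on $(r,t]$, and $\chi(p)=0$ otherwise. By Lemma~\ref{lem:change}(ii), for nonnegative or integrable $\Phi$,
\begin{equation}\label{eq:cv}
N\int\one_{(z_1,\vartheta_1)\sim(z_2,\vartheta_2)}\,\Phi(z_1,z_2,p)\,dz_1\,dz_2=\int_{t-\eta<r<t}\chi(p)\,\Phi(\Xi(p),p)\,d\mu(p).
\end{equation}

Call $p$ \emph{generic} if $u=v-v_*$ satisfies $u\cdot\omega>0$ and $u\cdot v\ne0$, and neither $u$ nor $v'-v_*'$ is parallel to a nonzero vector of $\Z^d$. For the measure $\mu$, almost every $p$ is generic. For generic $p$, remark (S) gives $\chi(p)\to1$ in probability.

The next lemma is the only place where the noise has to be large. Let $\tilde\theta_i$ be independent copies of the noises, independent of everything else, and write $y_i=y_i(t)$.

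\begin{lemma}\label{lem:links}
\begin{enumerate}[(i)]
\item Let each $\vartheta_i$ be $\theta_i$, $\tilde\theta_i$ or $0$, and write $i\sim j$ for $(y_i,\vartheta_i)\sim(y_j,\vartheta_j)$. Then
\[
\PP(1\sim2)\le C\eta/N,\qquad\PP(1\sim2,\ 1\sim3)\le C\eta^2/N^2 .
\]
\item For bounded measurable $\phi$,
\[
\Big|N\,\E\big[\phi(p)\one_{(y_1,\theta_1)\sim(y_2,\theta_2)}\big]-\int_{t-\eta<r<t}\phi\,f'f_*'\,d\mu\Big|\le C\|\phi\|_\infty\eta^2+o(1).
\]
\item If $\sigma/\eps\to\infty$, then
\[
\Big|N\,\E\big[\phi(p)\one_{(y_1,\tilde\theta_1)\sim(y_2,\theta_2)}\big]-\int_{t-\eta<r<t}\phi\,ff_*\,d\mu\Big|\le C\|\phi\|_\infty\eta^2+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Speeds are constant along free paths. By Lemma~\ref{lem:change}(i), given $z_1$, $v_j$ and the noises, the positions $x_j$ which produce a link have measure at most $C\eta(|v_1|+|v_j|)/N$. We conclude by Lemma~\ref{lem:lanford}(i) with $k=2,3$.

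\smallskip\noindent
(ii) and (iii). By \eqref{eq:cv}, in both cases the expectation multiplied by $N$ equals
\[
\int_{t-\eta<r<t}\phi(p)\,\E\big[\chi(p)\,G_2(t,\Xi(p)|\theta_1,\theta_2)\big]\,d\mu(p).
\]
Here $\chi$ and $\Xi$ are computed with $(\theta_1,\theta_2)$ in case (ii), and with $(\tilde\theta_1,\theta_2)$ in case (iii). By Lemma~\ref{lem:lanford}(ii), at the cost $C\|\phi\|_\infty\eta^2$ we may replace the density by $G_2(t-\eta,\Xi^-)$. In both cases $\Xi^-$ is obtained from $\Xi(p)$ by the backward two-sphere dynamics with the true noises $(\theta_1,\theta_2)$. The integrand has a Gaussian bound, so it is enough to find the limit in probability of $\Xi^-$ for a fixed generic $p$. For velocities $w,w_*$ put
\[
\zeta(w,w_*)=\big(x-(r-t+\eta)w,\ w,\ x-(r-t+\eta)w_*,\ w_*\big).
\]

In case (ii), the two spheres retrace their paths to the contact at time $r$ and scatter. By (S) and genericity they do not touch again, with probability tending to one. So $\Xi^-\to\zeta(v',v_*')$.

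In case (iii), we claim that they miss each other. Let $\xi(s)\in\R^d$ be the relative position at time $t-s$ of the free paths with the true noises, lifted so that it is small at $s_0=t-r$. Let $v_1$ be the velocity of the first particle in $\Xi(p)$, so that $v_1\to v$. With $R,\tilde R$ the backward rotations of Lemma~\ref{lem:noise} for $\theta_1,\tilde\theta_1$,
\[
\xi(s_0)=\eps\omega+\int_0^{s_0}\big(\tilde R(s)-R(s)\big)\,v_1\,ds .
\]
Since $\eps/\sigma\to0$, Lemma~\ref{lem:noise}(ii) shows that $\xi(s_0)/\sigma$ converges in law to $(2s_0^3/3)^{1/2}\mathsf Av$, where $\mathsf A$ is distributed as in \eqref{eq:kick}. Take a unit vector $e\perp u$. It is not parallel to $v$, because $u\cdot v\ne0$. Hence $e\cdot\mathsf Av$ is a nondegenerate Gaussian variable.

On the other hand $\dot\xi\to-u$ uniformly, in probability. So there are random numbers $\rho_N\to0$ in probability such that, if $|\xi(s)|\le\eps$ for some $s\in[0,\eta]$, then
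\[
|e\cdot\xi(s_0)|\le\eps+\rho_N\,|\xi(s_0)-\xi(s)|\le\eps+\rho_N\,(|\xi(s_0)|+\eps).
\]
After division by $\sigma$, the right side tends to zero in probability, while the left side has a limit law without atoms. The probability of a contact therefore tends to zero; contacts with other periodic images are excluded by genericity. So $\Xi^-\to\zeta(v,v_*)$.

Both limits belong to $\Omega_2(t-\eta)$, so Lemma~\ref{lem:lanford}(iii) applies. Finally $|Q(f,f)|\le C(1+|v|)M$, and \eqref{eq:B} gives
\[
\big|f_{t-\eta}^{\otimes2}(\zeta(w,w_*))-f_r(x,w)f_r(x,w_*)\big|\le C\eta\,e^{-\beta(|w|^2+|w_*|^2)/2}.
\]
This contributes another error $C\|\phi\|_\infty\eta^2$.
\end{proof}

\section{Stability of the trajectories}\label{sec:stab}

Given two systems of hard spheres with the same labels, their \emph{joint collision graph} has an edge between $i$ and $j$ if these spheres collide during $[0,\tau]$ in at least one of the systems.

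\begin{lemma}\label{lem:merge}
Consider two systems of $n$ spheres. Fix all initial velocities, all kicks, and for each label the difference between its initial positions in the two systems. Let $\EE$ be the sum of the $2n$ squared speeds, and let $X\in(\T^d)^n$ be the initial positions in the first system. The set of $X$ for which both motions are defined and the joint collision graph has at most $n-m$ connected components has measure at most
\[
\frac{(\lambda\tau)^m}{m!},\qquad\lambda=\frac{C\,n^{3/2}\EE^{1/2}}N .
\]
\end{lemma}

\begin{proof}
For each $X$ we define \emph{histories} by induction on their length. Each history carries a partition of the labels into blocks. The empty history has singleton blocks and last time $t_0=0$. After the last time $t_{l-1}$ of a history of length $l-1$, let each block evolve in both systems as if it were isolated. A block is removed if it contains an overlap or as soon as its motion ceases to be defined. The history can be extended by $(t_l,i,j,c)$ if $t_l\ge t_{l-1}$, the labels $i,j$ lie in different blocks, and these spheres are at distance $\eps$ at time $t_l$ in system $c\in\{1,2\}$. The two blocks are then united.

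In the true motion, list in chronological order the collisions which join labels not yet connected, breaking ties arbitrarily. They form a history. So it suffices to bound $q_m(\tau)$, where $q_l(t)$ is the integral over $X$ of the number of histories of length $l$ with $t_l\le t$.

Fix a partition. The set of histories of length $l-1$ which end with this partition is unchanged if the initial positions of each block are translated by a vector depending on the block. Indeed all the contacts recorded so far take place inside blocks. We may therefore average the number of extensions over these translations. By Lemma~\ref{lem:change}(i) and conservation of energy, the average number of extensions with $t_l\le t$ is at most
\[
C\eps^{d-1}\int_{t_{l-1}}^t\sum_{c=1,2}\ \sum_{i<j}|v^c_i(s)-v^c_j(s)|\,ds\le\lambda\,(t-t_{l-1}),
\]
where the sum runs over labels which have not been removed. Summing over histories and partitions gives $q_l(t)\le\lambda\int_0^tq_{l-1}(s)\,ds$. Since $q_0=1$, the lemma follows.
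\end{proof}

For $B\subset\{1,\dots,N\}$ and $a\in(0,1/2)$ let $w_a(B)=a^{|B|}(1-a)^{N-|B|}$. This is a probability on subsets, and
\begin{equation}\label{eq:wa}
-\log w_a(B)\le|B|\log(1/a)+2aN .
\end{equation}

\begin{thm}\label{thm:stab}
Let $\tau_0$ be small enough. Let $Z(t)$ have an $f_0$-chaotic input, and let $Y(t)$ be as in Section~\ref{sec:short}. There are a coupling of the two systems and a random set of labels $\UU$ with $\E|\UU|=o(N)$, such that each particle $i\notin\UU$ has the same noise in both systems and satisfies $z_i(t)=y_i(t)$ for all $t\le\tau$.
\end{thm}

\begin{proof}
\emph{Step 1: a coupling with small entropy.} Let $\zeta$ and $\zeta'$ be the two inputs, that is, the lists of initial states and noises. Put $m_a=f_0^a\otimes P$. By \eqref{eq:ga} and Lemma~\ref{lem:tensor}, both inputs have entropy at most $2aN+o(N)$ relative to $m_a^{\otimes N}$. As $a$ is arbitrary, \eqref{eq:marton} provides a coupling in which $\zeta_i=\zeta_i'$ outside a random set $\BB$ with $\E|\BB|=o(N)$.

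We modify this coupling by making $\zeta_\BB$ and $\zeta'_\BB$ conditionally independent given $(\BB,\zeta_{\BB^c})$. This does not change the laws of $(\BB,\zeta)$ and $(\BB,\zeta')$. Call $\pi$ the resulting law of $(\BB,\zeta,\zeta')$. It does not depend on $a$.

Let $\pi_a$ be the following reference law. The set $\BB$ has law $w_a$, and $\zeta$ is independent of it, with law $m_a^{\otimes N}$. We put $\zeta'_i=\zeta_i$ for $i\notin\BB$, and draw $\zeta_i'$ independently from $m_a$ for $i\in\BB$. By the chain rule and conditional independence,
\begin{align*}
H(\pi|\pi_a)&=H\big(\law(\BB,\zeta)\,\big|\,w_a\otimes m_a^{\otimes N}\big)+\E\,H\big(\law(\zeta'_\BB\,|\,\BB,\zeta'_{\BB^c})\,\big|\,m_a^{\otimes\BB}\big)\\
&\le H\big(\law(\BB,\zeta)\,\big|\,w_a\otimes m_a^{\otimes N}\big)+H\big(\law(\BB,\zeta')\,\big|\,w_a\otimes m_a^{\otimes N}\big)\\
&\le H(\law\zeta\,|\,m_a^{\otimes N})+H(\law\zeta'\,|\,m_a^{\otimes N})-2\,\E\log w_a(\BB).
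\end{align*}
By \eqref{eq:wa}, $H(\pi|\pi_a)\le8aN+o(N)$.

\smallskip\noindent
\emph{Step 2: an exponential moment.} Let $\mathcal G$ be the event that both configurations lie in $\DD_N$ and both motions are defined. It has $\pi$-probability one. On $\mathcal G$, let $\UU$ be the union of the components of the joint collision graph which meet $\BB$. In both systems the particles outside $\UU$ evolve as an isolated system, with the same data and noises. So their trajectories coincide.

Let $B\subset U$, with $|B|=b$ and $|U|=n=b+m$. If $\BB=B$ and $\UU=U$, the particles of $U$ also evolve as if isolated, and their graph has at most $b$ components. Under $\pi_a$ and given $\BB=B$, the law of their data is at most $A^{2n}$ times the law obtained by replacing $f_0^a$ with $M$. Under the latter law $X$ is uniform and independent of the quantities fixed in Lemma~\ref{lem:merge}. The velocities are Gaussian, so $\E\,\EE^{m/2}\le(Cn)^{m/2}$ because $m\le n$. Thus
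\[
\pi_a(\mathcal G,\ \BB=B,\ \UU=U)\le a^bA^{2n}\,\frac{(C\tau n^2/N)^m}{m!}.
\]
There are at most $N^{b+m}/(b!\,m!)$ such pairs $(B,U)$, and $n^m/m!\le e^n$. If $\tau_0$ is small, independently of $a$, we get
\[
\int_{\mathcal G}e^{|\UU|}\,d\pi_a\le\sum_{b,m\ge0}\frac{(aN)^b}{b!}\,(e^3A^2)^{b+m}(C\tau)^m\le2\exp(e^3A^2aN).
\]

\smallskip\noindent
\emph{Step 3: conclusion.} We apply \eqref{eq:DV} to the function equal to $|\UU|$ on $\mathcal G$ and to $-\infty$ elsewhere. Under $\pi$ this gives $\E|\UU|\le(8+e^3A^2)\,aN+o(N)$. We let $a\to0$.
\end{proof}

By symmetry, Theorem~\ref{thm:stab} and Lemma~\ref{lem:lanford}(iii) imply
\begin{equation}\label{eq:short}
\sup_{t\le\tau}W_H(F^N_t,G^N_t)\to0,\qquad\sup_{t\le\tau}\|\Pi_1F^N_t-f_t\|_{L^1}\to0 .
\end{equation}
No lower bound on $\sigma$ is needed for this.

\section{Entropy production}\label{sec:prod}

\begin{thm}\label{thm:prod}
Assume $\sigma/\eps\to\infty$. For every $f_0$-chaotic input and every $t\in(0,\tau]$,
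\[
\limsup_N\frac1N\,H(F^N_t|M^{\otimes N})\le H(f_t|M).
\]
\end{thm}

\begin{proof}
By \eqref{eq:liouville} we must show that
\[
\mathcal I_N:=\frac1N\,H\big(\law(Z(t),\theta)\,\big|\,F^N_t\otimes P^{\otimes N}\big)
\]
satisfies $\liminf\mathcal I_N\ge H(f_0|M)-H(f_t|M)$. Fix $\delta\in(0,1)$ and put
\[
g=f+\delta M,\qquad\varphi=\log\frac gM,\qquad\psi(p)=\frac{g'g_*'}{gg_*}=e^{\varphi'+\varphi_*'-\varphi-\varphi_*}.
\]
The functions $\psi$ and $\log\psi$ are bounded by a constant $C_\delta$. Divide $(0,t]$ into windows $I_l=((l-1)\eta,l\eta]$, $1\le l\le L$, where $\eta=t/L$ is small. Let $\theta^l_i$ be the noise of particle $i$ in $I_l$.

\smallskip\noindent
\emph{Step 1: a family of test functions.} Let $S$ be a set of labels, $i\in S$, and let $\vartheta$ be a possible noise on $I_l$. Suppose that exactly one $j\in S$ with $j<i$ satisfies
\[
(z_i(l\eta),\vartheta)\sim(z_j(l\eta),\theta^l_j).
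\]
We then set $c^S_{i,l}(\vartheta)=\psi(p)$, where $p$ is the parameter of this link. In all other cases we set $c^S_{i,l}(\vartheta)=1$. Let $\bar c^S_{i,l}$ be the mean of $c^S_{i,l}(\vartheta)$ when $\vartheta$ is drawn from $P$, and define
\[
\Lambda^S(Z)=\sum_{l=1}^L\ \sum_{i\in S}\Big(\log c^S_{i,l}(\theta_i^l)+1-\bar c^S_{i,l}\Big).
\]

We view $\Lambda^S$ as a function of the final configuration $Z(t)$ and of the noise. Running the dynamics backward, $Z(l\eta)$ is determined by $Z(t)$ and the noise in the windows after $I_l$. Order the variables $\theta_i^l$ by decreasing $l$, and then by increasing $i$. For fixed $Z(t)$, the function $c^S_{i,l}(\cdot)$ depends only on variables which come before $\theta^l_i$. We integrate the variables one at a time, starting from the last, and use $\bar c\,e^{1-\bar c}\le1$. This gives
\[
\int e^{\Lambda^S}\,dP^{\otimes N}\le1\qquad\text{for almost every }Z(t)\in\DD_N .
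\]
The same bound holds for $\Lambda=\log\sum_Sw_a(S^c)\,e^{\Lambda^S}$. By \eqref{eq:DV}, $N\mathcal I_N\ge\E\,\Lambda$.

\smallskip\noindent
\emph{Step 2: reduction to the conditioned tensor product.} We use the coupling of Theorem~\ref{thm:stab} and keep only the term $S=\UU^c$ in $\Lambda$. The function $\Lambda^S$ involves only the trajectories and noises of the particles of $S$. Hence $\Lambda^{\UU^c}(Z)=\Lambda^{\UU^c}(Y)$, and \eqref{eq:wa} gives
\begin{equation}\label{eq:IN}
\mathcal I_N\ge\frac1N\,\E\,\Lambda^{\UU^c}(Y)-2a-o(1).
\end{equation}

From now on all quantities refer to the system $Y$. Let $\Lambda^*$ be $\Lambda^S$ for $S=\{1,\dots,N\}$. Let $D_{j,l}$ be the number of $i$ with $(y_i(l\eta),\theta^l_i)\sim(y_j(l\eta),\theta^l_j)$. Let $\tilde D_{j,l}$ be the same number with $\tilde\theta_i^l$ in place of $\theta_i^l$, averaged over $\tilde\theta$. Removing the labels of $\UU$ deletes their own terms. For $i\notin\UU$, it changes $c_{i,l}(\vartheta)$ only if $(y_i(l\eta),\vartheta)$ is linked to a particle of $\UU$. Therefore
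\[
|\Lambda^{\UU^c}(Y)-\Lambda^*(Y)|\le C_\delta\sum_{l=1}^L\ \sum_{j\in\UU}\big(1+D_{j,l}+\tilde D_{j,l}\big).
\]
By Lemma~\ref{lem:links}(i) and Jensen's inequality, $\E D_{j,l}^2+\E\tilde D_{j,l}^2\le C$. By the Cauchy--Schwarz inequality, the right side has expectation at most $C_\delta L\,(N\,\E|\UU|)^{1/2}=o(N)$. Letting $a\to0$ in \eqref{eq:IN}, we obtain
\[
\liminf_N\mathcal I_N\ge\liminf_N\frac1N\,\E\,\Lambda^*(Y).
\]

\smallskip\noindent
\emph{Step 3: computation of the mean.} For the full set of labels, we replace $\log c_{i,l}(\theta^l_i)$ by the sum of $\log\psi(p)$ over all links between $i$ and some $j<i$. Likewise we replace $c_{i,l}(\tilde\theta^l_i)-1$ by the corresponding sum of $\psi(p)-1$. If there are $k$ links, each error is at most $C_\delta k(k-1)$. By Lemma~\ref{lem:links}(i) its expectation is at most $C_\delta\eta^2$.

There are $N(N-1)/2$ pairs and $t/\eta$ windows. By symmetry and Lemma~\ref{lem:links}(ii) and (iii),
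\begin{equation}\label{eq:mean}
\liminf_N\mathcal I_N\ge\frac12\int_{0<r<t}\Big(f'f_*'\log\psi-ff_*\,(\psi-1)\Big)\,d\mu-C_\delta\,\eta .
\end{equation}
The left side does not depend on $\eta$, so we may drop the last term.

\smallskip\noindent
\emph{Step 4: the $H$-theorem.} The measure $\mu$ is invariant under $(v,v_*,\omega)\mapsto(v',v_*',-\omega)$. Using the weak form of $Q$, and then \eqref{eq:B} along characteristics,
\[
\frac12\int_{0<r<t}f'f_*'\log\psi\,d\mu=-\int_0^t\!\!\int_E\varphi\,Q(f,f)\,dz\,dr=\int_Eg_0\log\frac{g_0}M-\int_Eg_t\log\frac{g_t}M .
\]
Since $0\le f/M\le A$, this tends to $H(f_0|M)-H(f_t|M)$ as $\delta\to0$. Moreover $ff_*\psi\le g'g_*'$, so
\[
\int_{0<r<t}ff_*(\psi-1)\,d\mu\le\int_{0<r<t}(gg_*-ff_*)\,d\mu\le C\delta .
\]
We conclude by letting $\delta\to0$ in \eqref{eq:mean}.
\end{proof}

\section{Application to the Boltzmann equation}\label{sec:appli}

\subsection{Propagation of entropic chaos}
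The following is a more general version of Theorem~\ref{thm:main}(i) and Theorem~\ref{thm:unif}.

\begin{thm}\label{thm:general}
Assume $\sigma/\eps\to\infty$. For every $f_0$-chaotic input, $\sup_{t\le T}\Delta(F^N_t,f_t)\to0$. If $f$ is as in Theorem~\ref{thm:unif}, the supremum may be taken over all $t\ge0$.
\end{thm}

\begin{proof}
\emph{Step 1: iteration.} By \eqref{eq:short}, Theorem~\ref{thm:prod} and Lemma~\ref{lem:chaos}, $F^N_t$ is entropically $f_t$-chaotic for each $t\le\tau$. By \eqref{eq:restart}, the law of $(Z(\tau),\theta_{>\tau})$ is then an $f_\tau$-chaotic input. We repeat the argument from time $\tau$, comparing with the new conditioned tensor product $[f_\tau^{\otimes N}]_{\DD_N}$. The time $\tau_0$ depends only on $d,A,\beta$, so finitely many steps cover $[0,T]$. Thus entropic chaos holds at each $t\le T$, and $\sup_{t\le T}\|\Pi_1F^N_t-f_t\|_{L^1}\to0$.

\smallskip\noindent
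\emph{Step 2: uniformity on $[0,T]$.} The maps $t\mapsto f_t\in L^1$, $t\mapsto H(f_t|M)$ and $t\mapsto H(f_t|\gamma)$ are continuous. So it is enough to prove $\Delta(F^N_{t_N},f_t)\to0$ whenever $t_N\to t$. The first marginal converges to $f_t$ by Step 1. If $s<t$, or $s=t=0$, then \eqref{eq:mono} gives
\[
\limsup_N\frac1NH(F^N_{t_N}|M^{\otimes N})\le H(f_s|M).
\]
We let $s\to t$ and apply Lemma~\ref{lem:chaos}.

\smallskip\noindent
\emph{Step 3: all times.} Given $\kappa>0$, choose $T$ such that $H(f_t|\gamma)\le\kappa$ for all $t\ge T$. By \eqref{eq:mono} and Step 1, for $N$ large we have $\frac1NH(F^N_t|\gamma^{\otimes N})\le2\kappa$ for all $t\ge T$. We apply \eqref{eq:marton} to $F^N_t$ and to $f_t^{\otimes N}$, with $m=\gamma$. This gives
\[
\sup_{t\ge T}\Delta(F^N_t,f_t)\le2\sqrt\kappa+2\kappa ,
\]
and Step 2 covers $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
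The collision frequency is at most $C(1+|v|)$, so
\[
f_t(x,v)\ge f_0(x-tv,v)\,e^{-Ct(1+|v|)}.
\]
Hence $\log(f_t/\gamma)$ is continuous, with at most quadratic growth. By (i) and Lemma~\ref{lem:chaos}, $\Pi_1F^N_t$ converges to $f_t$ together with its energy. Therefore
\[
\frac1NH(F^N_t|f_t^{\otimes N})=\frac1NH(F^N_t|\gamma^{\otimes N})-\int\Pi_1F^N_t\,\log\frac{f_t}\gamma\to0 .
\]
The second claim follows from $\lfloor N/k\rfloor\,H(\Pi_kF^N_t|f_t^{\otimes k})\le H(F^N_t|f_t^{\otimes N})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
Suppose the claim is false. Along a subsequence there are times $t_N\in J$ at which the deviation event has probability at least $e^{-o(N)}$. Let $\QQ^N$ be $G^N_0\otimes P^{\otimes N}$ conditioned on this event, and let $\hat F^N_t$ be the law of $Z(t)$ under $\QQ^N$. The law $\QQ^N$ is symmetric, and $H(\QQ^N|G^N_0\otimes P^{\otimes N})=o(N)$.

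By the chain rule and Lemma~\ref{lem:tensor}, $e_N=o(N)$ and $H(\hat F^N_0|f_0^{\otimes N})=o(N)$. In particular $\Pi_1\hat F_0^N\to f_0$. As $\log(f_0/M)$ is upper semicontinuous and bounded above,
\[
\limsup_N\frac1NH(\hat F^N_0|M^{\otimes N})=\limsup_N\int\Pi_1\hat F^N_0\,\log\frac{f_0}M\le H(f_0|M).
\]
By Lemma~\ref{lem:chaos}, $\QQ^N$ is an $f_0$-chaotic input. Theorem~\ref{thm:general} then gives
\[
\kappa\le\E_{\QQ^N}\Big|\frac1N\sum_ig(z_i(t_N))-\int gf_{t_N}\Big|\le\|g\|_\infty\Big(2\,W_H(\hat F^N_{t_N},f_{t_N}^{\otimes N})+N^{-1/2}\Big)\to0,
\]
which is a contradiction.
\end{proof}

\subsection{Sharpness of the threshold}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By \eqref{eq:short} and Lemma~\ref{lem:chaos}, the second inequality follows from the first. Suppose that the first fails. By \eqref{eq:short}, along a subsequence we can couple $Y=Y(t)$ with a configuration $\bar Y$ of law $f_t^{\otimes N}$, so that on average $o(N)$ particles differ.

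\smallskip\noindent
\emph{Step 1: a statistic.} Let $\phi(x,v,v_*,\omega)=f'f'_*-ff_*$. In this proof $f$ is evaluated at the fixed time $t$. On the window $(t-\eta,t]$, consider the links along straight lines, with parameters $p_{ij}$, and put
\[
\Sigma(Z)=\frac1{N\eta}\sum_{i\ne j}\phi(p_{ij})\,\one_{(z_i,0)\sim(z_j,0)} .
\]
The number of links of a particle has a bounded second moment. For $Y$ this is Lemma~\ref{lem:links}(i), and for $\bar Y$ the proof is the same. By the Cauchy--Schwarz inequality, for each fixed $\eta$,
\begin{equation}\label{eq:Sigma}
\E\,\Sigma(Y)-\E\,\Sigma(\bar Y)\to0 .
\end{equation}

We compute both expectations with \eqref{eq:cv}, writing $r=t-\eta s$ with $s\in(0,1)$. We let $N\to\infty$ and then $\eta\to0$. All integrands have a Gaussian bound, so we may fix $s$ and a generic $(x,v,v_*,\omega)$. By continuity of $f$, the expectation $\E\,\Sigma(\bar Y)$ tends to $\int\phi\,ff_*\,d\nu$.

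\smallskip\noindent
\emph{Step 2: the last collisions remain visible.} For $Y$, Lemma~\ref{lem:lanford}(ii) shows that up to $O(\eta)$ the density in \eqref{eq:cv} is $\E\,G_2(t-\eta,\Xi^-)$. Here $\Xi(p)$ is computed along straight lines, and $\Xi^-$ with the true noises.

Since $\sigma=O(\eps)$, Lemma~\ref{lem:noise}(i) shows that the two backward rotations stay within $\eps$ of the identity on the window, outside an event of probability $O(\eta+h)$. When they do, the relative position of the free paths, divided by $\eps$, stays within $\eta(|v|+|v_*|)$ of a straight line which enters the unit ball transversally at $\omega$. For $\eta$ small, the two spheres therefore collide at a time $r+O(\eps)$ with a normal $\omega+O(\eta)$. They then separate, by (S).

As $N\to\infty$, every limit point of $\Xi^-$ is thus of the form $\zeta(w,w_*)$, with $(w,w_*)=(v',v_*')+O(\eta)$. By genericity these points form a relatively compact subset of $\Omega_2(t-\eta)$ when $\eta$ is small. Lemma~\ref{lem:lanford}(iii) and the continuity of $f$ give
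\[
\lim_{\eta\to0}\ \limsup_N\Big|\E\,\Sigma(Y)-\int\phi\,f'f'_*\,d\nu\Big|=0 .
\]
With \eqref{eq:Sigma}, this yields $\int\phi^2\,d\nu=0$. Since $\phi$ is continuous and even in $\omega$, it vanishes identically, contrary to the hypothesis.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{Accumulated rotations}
Fix $t$, and let $R(s)$ be the rotation which undoes the kicks of one particle in $(t-s,t]$. The free path which ends at $(x,v)$ is at $\big(x-\int_0^sR(s')v\,ds',\,R(s)v\big)$ at time $t-s$.

\begin{lemma}\label{lem:noise}
Let $0<s\le\min(t,1)$ be fixed.
\begin{enumerate}[(i)]
\item $\E\sup_{s'\le s}|R(s')-\Id|^2\le C\sigma^2(s+h)$.
\item If $\sigma>0$, then $\sigma^{-1}\int_0^s(R(s')-\Id)\,ds'$ converges in law to $(s^3/3)^{1/2}\mathsf A$, with $\mathsf A$ distributed as in \eqref{eq:kick}.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the kicks backward, so that $R_n=\exp(-\sigma\sqrt h\,\mathsf A_n)R_{n-1}$, $R_0=\Id$ and $nh\le s+h$. For antisymmetric $K$ we have $|e^K-\Id-K|\le|K|^2/2$ in operator norm. Hence
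\[
R_n-\Id=-\sigma\sqrt h\sum_{l\le n}\mathsf A_lR_{l-1}+O\Big(\sigma^2h\sum_{l\le n}|\mathsf A_l|^2\Big).
\]
The first sum is a martingale, and Doob's inequality gives (i). By (i), replacing $R_{l-1}$ with $\Id$ in this sum costs $O(\sigma^2)$ in $L^2$. So $\sigma^{-1}(R_n-\Id)=-\sqrt h\sum_{l\le n}\mathsf A_l+O(\sigma)$ in $L^2$. The time integral of the main term is Gaussian, and the variance of its entries above the diagonal tends to $\int_0^s\int_0^s\min(s',s'')\,ds'ds''=s^3/3$.
\end{proof}

\subsection{Change of variables}
\begin{lemma}\label{lem:change}
\begin{enumerate}[(i)]
\item For a Lipschitz path $\xi:[s,t]\to\T^d$,
\[
\int_{\T^d}\#\{r\in[s,t]:|y+\xi(r)|=\eps\}\,dy\le|\Sp^{d-1}|\,\eps^{d-1}\int_s^t|\dot\xi(r)|\,dr .
\]
\item Formula \eqref{eq:cv} holds for all values of the two noises.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) is the area formula for $(r,\omega)\mapsto\eps\omega-\xi(r)$, whose Jacobian is $\eps^{d-1}|\dot\xi(r)\cdot\omega|$.

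For (ii), cut the window at the kick times, and let $r$ range over one piece $(r_0,r_1)$. The state just before $r_1$ is
\[
\big(x+(r_1-r)v,\ v,\ x-\eps\omega+(r_1-r)v_*,\ v_*\big).
\]
As a function of $p$ it has Jacobian $\eps^{d-1}|(v-v_*)\cdot\omega|$. The free motion with kicks from there to time $t$ preserves the Lebesgue measure. Links with a grazing contact, or with a contact at a kick time, form a null set. Every other linked pair is the image of exactly one $p$ with $(v-v_*)\cdot\omega>0$ and $\chi(p)=1$, namely its latest contact. We sum over the pieces and use $N\eps^{d-1}=1$.
\end{proof}

\end{document}
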